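\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage[algo2e,ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1.4in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ball}{Ball}
\newcommand{\E}{\mathbb{E}}

\title{Interdicting Spreading Processes: A Subpolynomial\\
Approximation for Fire Containment in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the target of an interdiction is a fire or an infection, resources become available over time and must be placed before the process arrives. The standard model is Resource Minimization for Fire Containment (RMFC), which asks for the least number of vertices that must be protected per time step to keep a fire away from given terminals. Good approximations are known for trees and directed layered graphs, where the fire can be stopped but cannot be delayed. For general graphs, the best published ratio we know of is $O(\sqrt n)$.

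We give a deterministic polynomial-time algorithm for RMFC with ratio $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$ on all directed and undirected graphs. More generally, we obtain pseudoapproximations for interdicting a spreading process with arbitrary removal costs, vertex weights and budget schedules. For the Firefighter problem, this shows that $n^{o(1)}$ times as many firefighters suffice to efficiently keep the burned weight within a factor $1+o(1)$ of the optimum. The algorithm recursively rounds a linear program that describes the arrival times at triples of vertices.
\end{abstract}

\section{Introduction}

In an \emph{interdiction} problem, a limited budget is spent on removing parts of a system so as to obstruct whatever uses it. Often the object to be obstructed is a process that spreads through a network. The basic example is the \emph{Firefighter problem} of Hartnell~\cite{Har}. A fire starts at a vertex $s$ of a graph. In every step we may permanently protect $k$ vertices that are not burning, after which the fire spreads to all unprotected neighbors of burning vertices. The aim is to let few vertices burn. In the companion problem, \emph{Resource Minimization for Fire Containment} (RMFC), we are given a set of terminals and seek the least $k$ for which all of them can be saved. Besides fires, these problems model vaccination campaigns and the containment of computer viruses.

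Algorithmic progress has been concentrated on special graphs. For RMFC on trees, Chalermsook and Chuzhoy~\cite{CC} gave an $O(\log^* n)$-approximation, and Adjiashvili, Baggio and Zenklusen~\cite{ABZ} obtained a constant ratio. Directed layered graphs admit a logarithmic ratio~\cite{ACHS,CC}. For general graphs, the best result we know of is the $O(\sqrt n)$-approximation of Anshelevich, Chakrabarty, Hate and Swamy~\cite{ACHS}. The known lower bounds are much weaker. A ratio below $2$ is NP-hard~\cite{KM}, and Lee~\cite{Lee} excluded every constant ratio under a variant of the Unique Games Conjecture. If $k$ is fixed, then the number of saved vertices is NP-hard to approximate within $n^{1-\epsilon}$~\cite{ACHS}.

A useful response to such hardness is to allow a budget overrun. Burch et al.~\cite{Burch} introduced such \emph{pseudoapproximations} for network flow interdiction, and Hayrapetyan et al.~\cite{HKPS} obtained them for containing a process by a single cut. Chestnut and Zenklusen~\cite{CZ} turned the approach of Burch et al.\ into a general technique, which applies when a suitable dual linear program is integral. In all of these results the whole budget is available from the start.

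When the budget arrives over time, a new difficulty appears. In a tree or a directed layered graph, the time at which the fire can reach a vertex is known in advance. In a general graph it depends on our decisions. A good strategy may first force the fire onto a detour, and then use the time gained to pay for a larger cut. Forcing a detour is a length-bounded cut problem, whose natural relaxation has a polynomial integrality gap~\cite{Baier}. For instance, take $2L$ stages in series, each consisting of an arc of unit cost and a parallel path of two irremovable arcs. A delay of $L$ steps costs $L$. Yet putting the value $1/L$ on each removable arc fractionally covers all paths that are too short, at total cost $2$.

\medskip

We show that these difficulties cost only a subpolynomial factor. We obtain a $2^{O(\sqrt{\log n\log\log n})}$-approximation for RMFC on all graphs, as a consequence of a pseudoapproximation for a general model of interdiction over time.

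Our relaxation is of Sherali--Adams type~\cite{SA}. It specifies a joint distribution of arrival times for any three vertices. Suppose that it promises a delay of $h$ steps between two vertex sets with probability $\gamma$. We realize about a $1/K$ fraction of this delay by working inside a slab of the graph that carries about a $1/K$ fraction of the fractional cost. Inside the slab we measure time relative to local centers. This yields subproblems of the same form, in which $h\gamma$ is smaller by a factor $K$. Some of them concern long but unlikely delays, and others concern short but likely ones. The former are expensive to round, and the latter have to be rounded many times. These two effects cancel, so that each level of the recursion loses only a polylogarithmic factor.

Three ingredients are standard. Grouping time steps geometrically is common in work on firefighting~\cite{ABZ,CC}. We use reduced lengths with respect to vertex potentials as in~\cite{EK}, and the region growing argument of~\cite{GVY,LR}.

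\subsubsection*{Organization of the paper}

Section~\ref{sec:setting} defines the model and states our results. Section~\ref{sec:approach} presents the relaxation and reduces its rounding to the problem of realizing one promised delay. Section~\ref{sec:delay} solves this problem.

\section{Problem setting and results}\label{sec:setting}

An instance of \emph{spread interdiction} consists of a directed graph $G=(V,E)$, a source $s\in V$, costs $c:E\to\mathbb Z_{>0}\cup\{\infty\}$, weights $w:V\to\mathbb Z_{\ge0}$, a horizon $T\in\{1,\dots,|V|\}$, and integers $0\le B_0\le\dots\le B_{T-1}$. Here $B_t$ is the total budget available up to time $t$. A \emph{strategy} is a chain of removal sets $R_0\subseteq\dots\subseteq R_{T-1}\subseteq E$. It determines the sets of reached vertices
\[
U_0=\{s\},\qquad
U_{t+1}=U_t\cup\{v\mid (u,v)\in E\setminus R_t\text{ for some }u\in U_t\}.
\]
The problem is to find
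\begin{equation}\label{eq:problem}
\OPT=\min\{w(U_T)\mid c(R_t)\le B_t\text{ for all }t\}.
\end{equation}
The process stops for good once $U_{t+1}=U_t$, so the choice $T=|V|$ measures its final extent. Following the terminology of~\cite{CZ}, a strategy is \emph{$(\sigma,\tau)$-approximate} if $w(U_T)\le\sigma\OPT$ and $c(R_t)\le\tau B_t$ for all $t$.

From now on $n=|V|+|E|$, and $\log$ denotes the logarithm to base $2$. We assume that $n$ exceeds a sufficiently large constant, since smaller instances can be solved by enumeration.

\subsection{Firefighting as spread interdiction}

Let $H$ be a directed graph with $N$ weighted vertices and fire source $s$. An undirected edge is treated as two opposite arcs. We build $G$ by replacing each vertex $v\ne s$ with an arc $(v^-,v^+)$ of cost $1$, and each arc $(u,v)$ with $v\ne s$ with an arc $(u^+,v^-)$ of infinite cost. The source is $s^+$. The vertex $v^+$ gets the weight of $v$, and $v^-$ gets weight zero. If $v$ may not be protected, its arc gets infinite cost. Finally, $T=|V|$ and $B_t=k\lceil t/2\rceil$. Note that $n=O(N^2)$.

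\begin{lemma}\label{lem:fire}
Every way of protecting $k$ vertices of $H$ per step gives a feasible strategy for which $w(U_T)$ is the burned weight. Conversely, a strategy with $c(R_t)\le\tau B_t$ for all $t$ can efficiently be turned into a way of protecting $\lceil\tau\rceil k$ vertices per step with burned weight at most $w(U_T)$.
\end{lemma}
\begin{proof}
Since the removal sets form a chain, an arc can only bring in a new vertex immediately after its tail is first reached. Hence, if $v^-$ is reached, this first happens at an odd time $2i-1$. The vertex $v^+$ is then reached at time $2i$ if $(v^-,v^+)\notin R_{2i-1}$, and never otherwise. The process therefore coincides with the fire in $H$ when the vertices corresponding to $R_{2i-1}$ are protected by step $i$. Protections of vertices that already burn are ignored.

For the first claim, let $R_0=\emptyset$, and let $R_{2i-1}=R_{2i}$ correspond to the vertices protected in the first $i$ steps. For the second, note that $|R_{2i-1}|\le\tau ki$. If we protect the vertices in their order of appearance, $\lceil\tau\rceil k$ at a time, then none of them is protected later than required. Earlier protection never enlarges the fire.
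\end{proof}

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given an instance of~\eqref{eq:problem} and a rational $\epsilon\in[1/n,1]$, returns a $(1+\epsilon,\tau)$-approximate strategy with
\[
\tau=2^{O(\sqrt{\log n\log\log n})}\cdot\frac{\log(2+B_{T-1})}{\epsilon}.
\]
\end{theorem}

For RMFC, we give weight one to the terminals and zero to all other vertices. Unless the terminals are unreachable, we run the algorithm with $\epsilon=1$ for $k=1,\dots,N$ and stop as soon as $w(U_T)=0$. By Lemma~\ref{lem:fire}, this happens at the optimal value of $k$ or earlier. Since $B_{T-1}\le N^2$, we obtain the following.

\begin{corollary}\label{cor:rmfc}
RMFC on directed or undirected graphs with $N$ vertices has a deterministic polynomial-time $2^{O(\sqrt{\log N\log\log N})}$-approximation.
\end{corollary}

Choosing $\epsilon=2^{-\lceil\sqrt{\log N}\rceil}$ gives a pseudoapproximation for the Firefighter problem.

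\begin{corollary}\label{cor:ff}
Given a vertex-weighted graph with $N$ vertices and an integer $k\le N$, one can efficiently find a way of protecting $2^{O(\sqrt{\log N\log\log N})}\cdot k$ vertices per step such that the burned weight is at most $1+2^{-\sqrt{\log N}}$ times the least weight achievable with $k$ vertices per step.
\end{corollary}

Some overrun of the budget is unavoidable. The argument for Corollary~\ref{cor:rmfc} works with any finite $\sigma$ in place of $1+\epsilon$. Hence $\tau=1$ is NP-hard to achieve~\cite{KM}, and no constant $\tau$ is possible under the assumption of~\cite{Lee}.

\section{General approach to obtain pseudoapproximations}\label{sec:approach}

We describe a strategy by the times at which the vertices are reached, and relax this description as follows.

\begin{definition}[local labeling]
A \emph{local labeling} $\pi$ consists of a probability distribution on $\{0,\dots,T+1\}^Q$ for every $Q\subseteq V$ with $|Q|\le3$, such that the distribution for any subset of $Q$ is the corresponding marginal of the distribution for $Q$.
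\end{definition}

We write $\pi(v)$ for the label of $v$. Probabilities and expectations are well defined as long as they involve the labels of at most three vertices, and we will use no others. The cost of a local labeling is
\[
\cost(\pi)=\sum_{e=(u,v)\in E}c(e)\Pr[\pi(v)>\pi(u)+1],
\]
where $\infty\cdot0=0$.

We split time into phases in which the budget at most doubles. Let $t_0=0$. Given $t_j<T$, let $t_{j+1}$ be the first time $t>t_j$ with $B_t>2B_{t_j}$, or $T$ if there is none. Let $q$ be the index with $t_q=T$. Since $B_{t_j}\ge2^j-1$ for $j<q$, we have
\begin{equation}\label{eq:q}
q\le\min\{T,\;1+\log(1+B_{T-1})\}.
\end{equation}
For $j<q$, let $\pi_j$ be the local labeling obtained by truncating $\pi$ to phase $j$:
\[
\pi_j(v)=\min\bigl\{\max\{\pi(v),t_j\},\;t_{j+1}+1\bigr\}.
\]
Our relaxation is the following problem over local labelings $\pi$.
\begin{equation}\label{eq:lp}
\begin{array}{rll}
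\min&\displaystyle\sum_{v\in V}w(v)\Pr[\pi(v)\le T]\\[1.2em]
&\Pr[\pi(s)=0]=1\\
&\cost(\pi_j)\le2B_{t_j}&\forall j\in\{0,\dots,q-1\}
\end{array}
\end{equation}
An infinite cost forces the corresponding probability to be zero. Thus \eqref{eq:lp} is a linear program of polynomial size.

\begin{lemma}\label{lem:relax}
The optimal value of~\eqref{eq:lp} is at most $\OPT$.
\end{lemma}
\begin{proof}
Take an optimal strategy. Let $\pi(v)$ be the first $t$ with $v\in U_t$, or $T+1$ if $v\notin U_T$. This deterministic labeling has objective value $\OPT$. Suppose that $e=(u,v)$ satisfies $\pi_j(v)>\pi_j(u)+1$, and let $t=\pi_j(u)$. Then $t_j\le t\le t_{j+1}-1$, and hence $\pi(u)\le t$ and $\pi(v)\ge t+2$. So $u\in U_t$ and $v\notin U_{t+1}$, which implies $e\in R_t\subseteq R_{t_{j+1}-1}$. Therefore $\cost(\pi_j)\le B_{t_{j+1}-1}\le2B_{t_j}$.
\end{proof}

The next theorem says that a delay which a local labeling promises with probability $\gamma$ can be enforced with certainty.

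\begin{theorem}\label{thm:delay}
Let $\pi$ be a local labeling of finite cost. Let $b$ and $h$ be integers with $1\le h\le2n$, let $\delta\ge0$ and $\gamma\in[n^{-3},1]$, and let
\[
X=\{u\mid\Pr[\pi(u)>b]\le\delta\},\qquad
Y=\{v\mid\Pr[\pi(v)\ge b+h]\ge\delta+\gamma\}.
\]
One can efficiently find $R\subseteq E$ such that every $X$-$Y$ path in $E\setminus R$ has at least $h$ arcs, and $c(R)\le\rho\cdot\cost(\pi)/\gamma$, where $\rho=2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

We postpone its proof to Section~\ref{sec:delay} and first derive the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi$ be an optimal solution to~\eqref{eq:lp}, and let $\gamma=\epsilon/(2q)$. By~\eqref{eq:q} we have $\gamma\ge n^{-3}$. Define
\[
X_j=\{v\mid\Pr[\pi(v)>t_j]\le j\gamma\}\qquad\text{for }j\in\{0,\dots,q\}.
\]
For each $j<q$, apply Theorem~\ref{thm:delay} to $\pi_j$ with $b=t_j$, $h=t_{j+1}-t_j+1$ and $\delta=j\gamma$. For these parameters, $X=X_j$ and $Y\supseteq V\setminus X_{j+1}$. We obtain a set $R^j$ with $c(R^j)\le2\rho B_{t_j}/\gamma$ such that every path in $E\setminus R^j$ that starts in $X_j$ and has at most $t_{j+1}-t_j$ arcs ends in $X_{j+1}$. We return the strategy $R_t=\bigcup_{j:\,t_j\le t}R^j$.

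The numbers $B_{t_j}$ at least double from one phase to the next. Hence
\[
c(R_t)\le\frac{4\rho}{\gamma}B_t=\frac{8\rho q}{\epsilon}B_t,
\]
which by~\eqref{eq:q} is the claimed bound on $\tau$.

Next, $U_{t_j}\subseteq X_j$ for all $j$. This holds for $j=0$ because $\pi(s)=0$. Moreover, every vertex of $U_{t_{j+1}}$ is the end of a path from $U_{t_j}$ that has at most $t_{j+1}-t_j$ arcs and avoids $R_{t_j}\supseteq R^j$. So the claim follows by induction. In particular, every $v\in U_T$ satisfies $\Pr[\pi(v)\le T]\ge1-\epsilon/2$. By Lemma~\ref{lem:relax},
\[
w(U_T)\le\frac{\OPT}{1-\epsilon/2}\le(1+\epsilon)\OPT.\qedhere
\]
\end{proof}

\section{Realizing a delay: proof of Theorem~\ref{thm:delay}}\label{sec:delay}

Let $\kappa=\cost(\pi)$. If $\kappa=0$, then $\Pr[\pi(v)>i+1]\le\Pr[\pi(u)>i]$ for all arcs $(u,v)$ and all integers $i$. Chaining these inequalities shows that no $X$-$Y$ path has fewer than $h$ arcs, so $R=\emptyset$ suffices. Assume now that $\kappa>0$. To bring all numbers into a polynomial range, we define for $e=(u,v)$
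\begin{gather*}
x(e)=\Pr[\pi(v)>\pi(u)+1]+n^{-5},\\
\bar c(e)=\max\bigl\{\kappa/n,\;\min\{c(e),n^4\kappa\}\bigr\},\qquad
\omega(e)=\bar c(e)\,x(e).
\end{gather*}
Using $\bar c(e)\le\min\{c(e),n^4\kappa\}+\kappa/n$ and $x(e)\le2$, we get
\begin{equation}\label{eq:omega}
\omega(E)\le\kappa+\kappa+2\kappa=4\kappa,\qquad
\omega(e)\ge\frac{\kappa}{n^6}\ge\frac{\omega(E)}{n^7}\quad\forall e\in E.
\end{equation}
Throughout this section we use the parameters
\[
S=\bigl\lceil\sqrt{\log n\log\log n}\,\bigr\rceil,\quad
K=2^S,\quad I=\lceil7\log n\rceil+1,\quad\Gamma=100I^2S^2.
\]
Since $n$ is large, $K\ge6I^2S$.

\subsection{Tasks and reduced lengths}

For a potential $p:V\to\mathbb Z$, the \emph{reduced length} of $e=(u,v)$ is $\ell_p(e)=1+p(u)-p(v)$, and the \emph{reduced label} of $v$ is $\pi^p(v)=\pi(v)-p(v)$. For every potential,
\begin{equation}\label{eq:viol}
\Pr[\pi^p(v)-\pi^p(u)>\ell_p(e)]\le x(e).
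\end{equation}
The subproblems of our recursion have the following form.

\begin{definition}[task]\label{def:task}
A \emph{task} is a tuple $(F,p,X,Y,h,\gamma)$, where $F\subseteq E$, $p$ is a potential with $\ell_p\ge0$ on $F$, $X,Y\subseteq V$, $h\in\mathbb Z_{\ge1}$ and $\gamma>0$. It comes with a number $\delta$ and a \emph{reference} $\xi$, which is either an integer or the label of one fixed vertex plus an integer, such that
\[
\Pr[\pi^p(u)>\xi]\le\delta\quad\forall u\in X,\qquad
\Pr[\pi^p(v)\ge\xi+h]\ge\delta+\gamma\quad\forall v\in Y.
\]
\end{definition}

These conditions imply $X\cap Y=\emptyset$. The data of Theorem~\ref{thm:delay} form a task with $F=E$, $p=0$ and $\xi=b$. If part of the delay has already been achieved, then what remains is again a task.

\begin{lemma}\label{lem:residual}
Let $(F,p,X,Y,h,\gamma)$ be a task, let $F'\subseteq F$, and suppose that the $\ell_p$-distance $d$ from $X$ to $Y$ in $F'$ is less than $h$. One can efficiently find $p'$ such that $(F',p',X,Y,h-d,\gamma)$ is a task, and $\ell_{p'}(P)=\ell_p(P)-d$ for every $X$-$Y$ path $P$.
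\end{lemma}
\begin{proof}
Let $D(v)$ be the minimum of $d$ and the $\ell_p$-distance from $X$ to $v$ in $F'$, and let $p'=p+D$. For $e=(u,v)\in F'$ we have $\ell_{p'}(e)=\ell_p(e)+D(u)-D(v)\ge0$. Since $D=0$ on $X$ and $D=d$ on $Y$, the remaining claims hold with the same $\xi$ and $\delta$.
\end{proof}

We will design a procedure \textsc{Push} that takes a task and removes arcs so that the distance from $X$ to $Y$ becomes at least $h/(2K)$. By Lemma~\ref{lem:residual}, we can repeat it to reach any integral target $g\le h$. This is done in Algorithm~\ref{alg:extend}.

\begin{algorithm2e}[h]
\DontPrintSemicolon
$R=\emptyset$.\;
\While{the $\ell_p$-distance $d$ from $X$ to $Y$ in $F\setminus R$ is less than $g$}{
Obtain $p'$ from Lemma~\ref{lem:residual} with $F'=F\setminus R$.\;
$R=R\cup\textsc{Push}(F\setminus R,p',X,Y,h-d,\gamma)$.\;
}
\Return{$R$.}
\caption{\textsc{Extend}, for a task $(F,p,X,Y,h,\gamma)$ and a target $g\le h$}
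\label{alg:extend}
\end{algorithm2e}

\subsection{Decomposing a task}\label{sec:decomp}

Fix a task $(F,p,X,Y,h,\gamma)$ with $h>K$, and let
\[
a=\lfloor h/K\rfloor\ge\frac h{2K},\qquad\Delta=3I^2Sa\le\frac h2.
\]
We want to destroy all $X$-$Y$ paths of length less than $a$. For $W\subseteq V$, let $\vol(W)$ be the sum of $\omega(e)$ over all arcs $e\in F$ with tail in $W$.

We first assign a height to each vertex. Let $\phi(y)=\min\{1,\max\{0,(y-\delta)/\gamma\}\}$ and
\[
m(v)=\sum_{i=0}^{h-1}\phi\bigl(\Pr[\pi^p(v)>\xi+i]\bigr).
\]
By Definition~\ref{def:task}, $m=0$ on $X$ and $m=h$ on $Y$. The following bound on the growth of $m$ does not involve $\xi$. This lets us discard the old reference at each level of the recursion, and it is the reason why distributions on three vertices suffice. We write $y^+=\max\{y,0\}$.

\begin{lemma}\label{lem:growth}
For all $u,v\in V$ and all integers $g\ge0$,
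\[
m(v)-m(u)\le g+\frac1\gamma\,\E\Bigl[\min\bigl\{h,\;(\pi^p(v)-\pi^p(u)-g)^+\bigr\}\Bigr].
\]
\end{lemma}
\begin{proof}
We may assume $g<h$. The first $g$ terms of $m(v)$ sum to at most $g$. We compare its term $i+g$ with term $i$ of $m(u)$. Since $\phi$ is nonnegative, nondecreasing and $(1/\gamma)$-Lipschitz,
\begin{align*}
m(v)-m(u)
&\le g+\frac1\gamma\sum_{i=0}^{h-1-g}\bigl(\Pr[\pi^p(v)>\xi+i+g]-\Pr[\pi^p(u)>\xi+i]\bigr)^+\\
&\le g+\frac1\gamma\sum_{i=0}^{h-1-g}\Pr[\pi^p(u)\le\xi+i<\pi^p(v)-g].
\end{align*}
All of these events depend on the same three labels. For every outcome of those labels, at most $\min\{h,(\pi^p(v)-\pi^p(u)-g)^+\}$ of the events occur.
\end{proof}

For $\theta\in[0,h/2)$, define a slab $L$, its bottom part $Z$, and the set $J$ of short arcs that jump over this bottom part:
\begin{align*}
L&=\{v\mid\theta<m(v)\le\theta+\Delta\},\qquad
Z=\{v\mid\theta<m(v)\le\theta+a\},\\
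J&=\{e=(u,v)\in F\mid\ell_p(e)<a,\;m(u)\le\theta<m(v)-a\}.
\end{align*}

\begin{lemma}\label{lem:slab}
One can efficiently find $\theta\in[0,h/2)$ such that
\[
\bar c(J)\le\frac{4\,\omega(F)}\gamma\qquad\text{and}\qquad
\vol(L)\le\frac{12I^2S}K\,\omega(F).
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:viol} and Lemma~\ref{lem:growth} with $g=a$, every arc $e=(u,v)$ with $\ell_p(e)<a$ satisfies $m(v)-m(u)-a\le h\,x(e)/\gamma$. So for a uniformly random $\theta$, an arc $e$ lies in $J$ with probability at most $2x(e)/\gamma$. A vertex lies in $L$ with probability at most $2\Delta/h$. Hence the expectation of $\gamma\,\bar c(J)+(h/\Delta)\vol(L)$ is at most $4\,\omega(F)$. This quantity is piecewise constant in $\theta$ with $O(n)$ breakpoints, so we can find a minimizer. The claim follows from $\Delta/h\le3I^2S/K$.
\end{proof}

Fix this $\theta$. For a center $r\in Z$ and $i\in\{0,\dots,I\}$, define
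\[
\Ball(r,i)=\Bigl\{v\;\Big|\;\Pr\bigl[\pi^p(v)-\pi^p(r)>i\,2^ja\bigr]\le i\,2^{-j}\gamma\quad\forall j\in\{1,\dots,S\}\Bigr\}.
\]
These sets contain $r$ and are increasing in $i$. A vertex can fail to be in a ball for any of $S$ reasons, ranging from a short and likely delay relative to $r$ to a long and unlikely one. No ball extends above the slab.

\begin{lemma}\label{lem:ball}
If $r\in Z$ and $v\in\Ball(r,I)$, then $m(v)\le\theta+\Delta<h$.
\end{lemma}
\begin{proof}
Let $D=\pi^p(v)-\pi^p(r)$ and $g=2Ia$. The intervals $[I2^ja,I2^{j+1}a)$ for $j\in\{1,\dots,S\}$ cover $[g,g+h)$, because $2Ia(K-1)\ge h$. Hence
\[
\E\bigl[\min\{h,(D-g)^+\}\bigr]=\int_g^{g+h}\Pr[D>y]\,dy
\le\sum_{j=1}^SI2^ja\cdot I2^{-j}\gamma=I^2Sa\gamma.
\]
Lemma~\ref{lem:growth} now gives $m(v)\le\theta+a+2Ia+I^2Sa\le\theta+\Delta$. Finally, $\theta<h/2$ and $\Delta\le h/2$.
\end{proof}

We cover $Z$ by region growing. A \emph{region} is a tuple $(r,i,C,C')$ with $r\in Z$, $0\le i<I$, $C\subseteq\Ball(r,i)$ and $C\subseteq C'\subseteq L$.

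\begin{lemma}\label{lem:regions}
One can efficiently find at most $n$ regions with the following properties.
\begin{enumerate}[(i)]
\item The volumes $\vol(C')$ sum to at most $2\vol(L)$.
\item For every $W\subseteq V$ that intersects $Z$, some region satisfies $W\cap C\ne\emptyset$ and $W\cap L\cap\Ball(r,i+1)\subseteq C'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $L'=L$. While there is a vertex $r\in Z\cap L'$, let $C_i=\Ball(r,i)\cap L'$ and choose $i<I$ with $\vol(C_{i+1})\le2\vol(C_i)$. Such an index exists. Otherwise $\vol(C_1)>0$, and~\eqref{eq:omega} would give $\vol(C_I)>2^{I-1}\omega(E)/n^7\ge\omega(E)$. Record the region $(r,i,C_i,C_{i+1})$ and delete $C_i$ from $L'$.

The deleted sets are nonempty disjoint subsets of $L$, which gives (i) and the bound on the number of regions. They also cover $Z$. For (ii), take the first region whose deleted set intersects $W$. When this region was formed, $W\cap L$ was still contained in $L'$.
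\end{proof}

For every region $(r,i,C,C')$ and every $j\in\{1,\dots,S\}$ we form the \emph{subtask}
\begin{equation}\label{eq:subtask}
\bigl(F',\;p,\;C,\;Y_j,\;2^ja,\;2^{-j}\gamma\bigr),
\end{equation}
where $F'$ consists of the arcs of $F$ with tail in $C'$, and
\[
Y_j=\bigl\{v\;\big|\;\Pr[\pi^p(v)-\pi^p(r)>(i+1)2^ja]>(i+1)2^{-j}\gamma\bigr\}.
\]
Since $C\subseteq\Ball(r,i)$, this is a task with reference $\pi^p(r)+i2^ja$ and with $i2^{-j}\gamma$ in the role of $\delta$. Note that $\omega(F')=\vol(C')$.

\begin{lemma}\label{lem:cross}
Every $X$-$Y$ path $P$ in $F\setminus J$ with $\ell_p(P)<a$ contains, for one of the subtasks~\eqref{eq:subtask}, a $C$-$Y_j$ path in $F'$.
\end{lemma}
\begin{proof}
The path starts at height $0\le\theta$ and ends at height $h>\theta$. Let $P'$ be the part of $P$ strictly after its last vertex of height at most $\theta$. All arcs of $P$ have length less than $a$ and none lies in $J$, so $P'$ starts in $Z$. Apply Lemma~\ref{lem:regions}(ii) to the vertex set of $P'$. Let $(r,i,C,C')$ be the resulting region, and let $u$ be a vertex of $P'$ in $C$.

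By Lemma~\ref{lem:ball}, the last vertex of $P'$ is not in $\Ball(r,i+1)$. Let $v$ be the first vertex after $u$ outside this ball. Then $v\in Y_j$ for some $j$. All other vertices of the subpath from $u$ to $v$ lie in $\Ball(r,i+1)$. They also lie in $L$, by the choice of $P'$ and Lemma~\ref{lem:ball}. Hence they lie in $C'$, and the subpath is contained in $F'$.
\end{proof}

\subsection{The recursion and its analysis}

Algorithm~\ref{alg:push} combines this decomposition with two base cases.

\begin{algorithm2e}[h]
\DontPrintSemicolon
\lIf{$\gamma\le n^{-5}$}{\Return{$F$.}}
\lIf{$h\le K$}{\Return{an $X$-$Y$ cut of minimum $\bar c$-cost in $(V,\{e\in F\mid\ell_p(e)=0\})$.}}
Compute $a$, $J$ and the subtasks~\eqref{eq:subtask} as in Section~\ref{sec:decomp}.\;
Run \textsc{Extend} with target $a$ on every subtask.\;
\Return{the union of $J$ and all sets returned by these runs.}
\caption{\textsc{Push}, for a task $(F,p,X,Y,h,\gamma)$}
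\label{alg:push}
\end{algorithm2e}

\begin{lemma}\label{lem:push}
Let $k\in\mathbb Z_{\ge0}$. On a task with $h\gamma\le K^kn^{-5}$, \textsc{Push} has recursion depth at most $k$ and returns a set $R\subseteq F$ with the following properties.
\begin{enumerate}[(i)]
\item Every $X$-$Y$ path in $F\setminus R$ has $\ell_p$-length at least $h/(2K)$.
\item $\bar c(R)\le\Gamma^k\omega(F)/\gamma$.
\item The $\omega$-values of the arc sets of all calls to \textsc{Push}, including the initial one, sum to at most $\Gamma^k\omega(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with the two base cases, in which (iii) is trivial. If $\gamma\le n^{-5}$, then no $X$-$Y$ path remains. Moreover, $x(e)\ge\gamma$ for all $e$, so $\bar c(F)\le\omega(F)/\gamma$.

In the second base case, every remaining path contains an arc of positive integral length. Its length is therefore at least $1\ge h/(2K)$. To bound the cost, let $y(v)=\Pr[\pi^p(v)>\xi]$. By~\eqref{eq:viol}, every arc $e=(u,v)$ of length zero satisfies $y(v)\le y(u)+x(e)$. For $\eta$ uniform in $[\delta,\delta+\gamma)$, the set $\{v\mid y(v)\le\eta\}$ contains $X$ and avoids $Y$, and such an arc $e$ leaves it with probability at most $x(e)/\gamma$. Hence the minimum cut costs at most $\omega(F)/\gamma$.

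We now use induction on $k$. If $k=0$, then $h\ge1$ implies that the first base case applies. So let $k\ge1$ and suppose that neither base case applies. Consider the run of \textsc{Extend} on a subtask~\eqref{eq:subtask} with index $j$. Each of its calls to \textsc{Push} has parameters $h'=2^ja-d$ and $\gamma'=2^{-j}\gamma$, where $0\le d<a$. Since
\[
h'\gamma'\le a\gamma\le h\gamma/K\le K^{k-1}n^{-5},
\]
the induction hypothesis applies to this call. By Lemma~\ref{lem:residual}, the call increases $d$ by at least $h'/(2K)\ge2^ja/(4K)$. The run thus reaches its target $a$ after at most $4K/2^j$ calls.

Consequently, for every subtask, all $C$-$Y_j$ paths in $F'\setminus R$ have length at least $a$. Lengths on $F$ are nonnegative, so Lemma~\ref{lem:cross} shows that no $X$-$Y$ path in $F\setminus R$ has length less than $a$. This proves (i).

The cost of the run on one subtask is at most
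\[
\frac{4K}{2^j}\cdot\Gamma^{k-1}\frac{\vol(C')}{2^{-j}\gamma}
=4K\,\Gamma^{k-1}\frac{\vol(C')}{\gamma},
\]
which does not depend on $j$. By Lemmas~\ref{lem:slab} and~\ref{lem:regions}, the volumes $\vol(C')$ of all regions sum to at most $24I^2S\,\omega(F)/K$. Summing over the regions and the $S$ indices, and adding the cost of $J$, we obtain
\[
\bar c(R)\le\bigl(4+96I^2S^2\,\Gamma^{k-1}\bigr)\frac{\omega(F)}\gamma\le\Gamma^k\frac{\omega(F)}\gamma.
\]
This proves (ii). In the same way, the sum in (iii) is at most
\[
\omega(F)+\sum_{j=1}^S\frac{4K}{2^j}\cdot\Gamma^{k-1}\cdot\frac{24I^2S}K\,\omega(F)\le\Gamma^k\omega(F).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delay}]
Run \textsc{Extend} on the task $(E,0,X,Y,h,\gamma)$ with target $h$, and let $R$ be its output. Since $\ell_0=1$ on all arcs, every $X$-$Y$ path in $E\setminus R$ has at least $h$ arcs.

We have $h\gamma\le2n\le n^2$, so Lemma~\ref{lem:push} applies in each iteration with $k=\lceil7\log n/S\rceil$. At the start of an iteration $h-d$ is a positive integer, and the iteration multiplies it by at most $1-1/(2K)$. Hence there are at most $2K\ln(2n)+1$ iterations. By~\eqref{eq:omega},
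\[
\bar c(R)\le\rho\,\frac\kappa\gamma,\qquad\text{where }\rho=4\bigl(2K\ln(2n)+1\bigr)\Gamma^k.
\]
Because $\log\Gamma=O(\log\log n)$ and $k=O(\sqrt{\log n/\log\log n})$, we have $\rho=2^{O(\sqrt{\log n\log\log n})}$. In particular $\rho<n$, and $\gamma\ge n^{-3}$ gives $\bar c(R)<n^4\kappa$. So no arc of $R$ had its cost lowered in the definition of $\bar c$, and therefore $c(R)\le\bar c(R)$.

It remains to bound the running time. \textsc{Push} is only called when its arc set contains a path between two disjoint vertex sets, so this arc set is nonempty. By~\eqref{eq:omega} and Lemma~\ref{lem:push}(iii), each iteration above causes at most $n^7\Gamma^k\le n^8$ calls. Apart from its recursive calls, each of them takes polynomial time. All numbers have polynomial encoding length, since at each of the at most $k$ levels the parameter $h$ does not increase, the potentials grow by at most $2n$, and $\gamma$ is divided by a power of two that is at most $K$.
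\end{proof}

\section{Conclusions}

We gave pseudoapproximations for interdicting a spreading process when the budget becomes available over time. For RMFC on general graphs, they lower the approximation ratio from $O(\sqrt n)$ to $2^{O(\sqrt{\log n\log\log n})}$. For the Firefighter problem, a subpolynomial increase in the number of firefighters suffices to come within a factor $1+o(1)$ of the optimal burned weight.

Our analysis loses a polylogarithmic factor at each level of the recursion, and it does not settle whether RMFC admits a polylogarithmic approximation. It would also be interesting to know whether the dependence on $\log B_{T-1}$ in Theorem~\ref{thm:main} can be avoided.

\end{document}
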